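\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[top=1in,bottom=1in,left=1.25in,right=1.25in]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fq}{\mathfrak{q}}
\DeclareMathOperator{\QDM}{QDM}
\DeclareMathOperator{\NE}{NE}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\dom}{dom}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Br}{Br}
\newcommand{\Var}{\mathrm{Var}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
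\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title{QUANTUM COHOMOLOGY OF QUADRIC FIBRATIONS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the quantum counterpart of Kuznetsov's semiorthogonal decomposition for quadric fibrations. Let $X\to B$ be a fibration in quadrics of even dimension $n$ with simple degeneration. At the generic point, the big quantum $D$-module of $X$ is the direct sum of $n$ copies of that of $B$ and of that of the discriminant double cover, twisted by the $B$-field of the Clifford algebra. No positivity is assumed, and all cohomology classes are included. For quadrics of any dimension and arbitrary singular fibres, we show that the summands which dominate the base are $n$ copies of the quantum $D$-module of $B$ and a Morita invariant of the even Clifford algebra. The proofs combine the blow-up formula with congruences coming from the monodromy of the critical values of the mirror of a quadric.
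\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By a principle going back to Dubrovin \cite{Dub98} and Kontsevich, the natural semiorthogonal decompositions of the derived category of a smooth projective variety should be reflected by direct sum decompositions of its quantum $D$-module. Quadrics are a basic example. Hu \cite{Hu22} identified the Frobenius manifold of an $n$-dimensional quadric with that of a Landau--Ginzburg model. For even $n$ this model has $n+2$ critical points. Of these, $n$ have the critical values $n\zeta^j(4q)^{1/n}$, where $\zeta=e^{2\pi i/n}$, and match $n$ exceptional line bundles. The other two have critical value $0$ and match the two spinor bundles.

On the categorical side this picture extends to families. Let $\pi:X\to B$ be a flat family of $n$-dimensional quadrics in the projectivization of a vector bundle, with $X$ and $B$ smooth, connected and projective over $\C$. We say that $\pi$ has \emph{simple degeneration} if all fibres have corank at most one. The discriminant $\Delta\subset B$ is then smooth. If $n$ is even, the rulings of the fibres form a double cover $\widetilde B\to B$ branched along $\Delta$, and the even Clifford algebra defines a class $\alpha\in\Br(\widetilde B)$. Kuznetsov \cite{Kuz08} proved that
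\begin{equation}\label{eq-kuz}
D^b(X)=\big\langle D^b(\widetilde B,\alpha),\ \underbrace{D^b(B),\dots,D^b(B)}_{n}\big\rangle .
\end{equation}

Orlov's decompositions for projective bundles and blow-ups have quantum counterparts, due to Iritani--Koto \cite{IK23} and Iritani \cite{Iri23}. Much less is known about (\ref{eq-kuz}). The double cover appears as a phase of the gauged linear sigma model of an intersection of quadrics \cite{CDHPS10}. For a standard conic bundle over a rational surface with $2K_B+\Delta$ nef, Cavenaghi, Katzarkov, Pomerleano and Zhang \cite{CKPZ26} exhibited a local factor of the even quantum cohomology, and computed its dimension and those of the powers of its radical. In general the usual tools do not apply. The divisor $X$ in its projective bundle need not be nef, much of its cohomology need not be ambient, there is no torus action, and $\pi$ has singular fibres.

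We write $\QDM(W)$ for the big quantum $D$-module of $W$. For $\alpha\in\Br(W)$, we write $\QDM(W,\alpha)$ for the variant in which a curve of class $\beta$ is counted with the weight $\chi(\beta)$, where $\chi$ is a $B$-field for $\alpha$ (Definition \ref{def-Bfield}). If $H^3(W,\Z)$ has no torsion one can take $\chi=1$. Our main result reads as follows.

\begin{theorem}[= Theorem \ref{thm-even}]\label{thm-even-intro}
Let $\pi:X\to B$ have even relative dimension $n\geq2$ and simple degeneration. At the generic point of the parameter space of $X$, there are an invertible formal change of variables
$(\varsigma_0,\dots,\varsigma_n):H^*(X)\to H^*(\widetilde B)\oplus H^*(B)^{\oplus n}$
and an isomorphism
\[
\QDM(X)\ \cong\ \varsigma_0^*\QDM(\widetilde B,\alpha)\ \oplus\ \bigoplus_{j=1}^n\varsigma_j^*\QDM(B).
\]
It is linear over the Novikov ring of $B$, and preserves the connections and the Poincar\'e pairings.
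\end{theorem}

So the two critical points with value $0$ in Hu's mirror, when the quadric varies, carry the whole genus $0$ theory of the twisted double cover.

For an arbitrary morphism to $B$, the quantum $D$-module splits into \emph{blocks} according to the quantum product defined by vertical curves. A block is \emph{dominant} if the class of a fibre acts on it nontrivially. Our second result puts no condition on the parity of $n$ or on the singular fibres.

\begin{theorem}[= Theorem \ref{thm-general}]\label{thm-general-intro}
Let $X\to B$ be a morphism of smooth connected projective varieties whose generic fibre is the quadric of a nondegenerate form $q$ of rank $n+2\geq3$ over $\C(B)$. The dominant blocks of $\QDM(X)$ are $n$ copies of $\QDM(B)$ and at most two others. The latter depend only on the Morita class of the even Clifford algebra $C_0(q)$. If the class of $C_0(q)$ extends to $\alpha\in\Br(Y)$ for a smooth projective model $Y\to B$ of its centre, they are the dominant blocks of $\QDM(Y,\alpha)$.
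\end{theorem}

For standard conic bundles, and their analogues of odd relative dimension, all blocks are dominant (Theorem \ref{thm-odd}). We also obtain a criterion for generic semisimplicity (Corollary \ref{cor-ss}).

Our proof is indirect. Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY25} used the blow-up formula to turn the generic blocks, which they call atoms, into an additive invariant of varieties. We construct a relative version, defined on $K_0(\Var_K)/(\LL-1)$ for $K=\C(B)$. If the generic fibre contains enough linear subspaces, the theorems then follow from hyperbolic reduction, as used by Kuznetsov--Shinder \cite{KSh18}. In general they do not, because the required identity is false in the Grothendieck ring (Remark \ref{rem-false}).

The additional input is the cyclic symmetry of the nonzero critical values of a quadric. Kuznetsov and Smirnov \cite{KSm20} related this symmetry to residual categories. We use it to obtain congruences. Let $x$ be the class of the quadric of $q$ minus its dimension. Adding hyperbolic planes to $q$ does not change $x$, and makes the dimension $n$ as large as we like. The blocks with nonzero critical value then contribute $0$ modulo $n$. It follows that the virtual class $x$ has an \emph{effective} sum of atoms, and that for $q$ of odd rank the number of atoms of $x^k$ is bounded in $k$. On the other hand, the error term in Theorem \ref{thm-general-intro} is annihilated by a polynomial in $x$ with roots $-3,-5,\dots$. So it has no atoms. Forms of even rank need one more congruence, for a Weil restriction. The $B$-field comes from a monodromy argument on a Severi--Brauer scheme. The only Gromov--Witten invariants that we need to know are the three-point invariants of quadrics and projective spaces.

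The method has limitations. Our isomorphism is not explicit, and we obtain it at the generic point only. As in \cite{Iri23}, it is formal in the loop variable $z$, so it does not compare (\ref{eq-kuz}) with the Stokes structure. For odd $n$, one expects the Clifford block to be the twisted orbifold quantum $D$-module of the square root stack of $(B,\Delta)$. We do not prove this when $\Delta\neq\emptyset$.

In Section \ref{sec-conn} we define atoms over a base and derive their blow-up formula. In Section \ref{sec-dom} we study dominant atoms. Section \ref{sec-cong} contains the congruence, and in Section \ref{sec-cliff} we apply it to quadrics over $\C(B)$. In Section \ref{sec-main} we identify the $B$-field and prove the theorems.

\section{Quantum connections over a base}\label{sec-conn}

Throughout, $B$ is a smooth connected complex projective variety of dimension $d$. Cohomology has complex coefficients unless stated otherwise, and $b(W)=\dim H^*(W)$. We denote by $\NE(W)\subset H_2(W,\Z)$ the monoid of effective curve classes, and by $N(W)$ its image in $H_2(W,\Q)$. The letter $\Omega$ denotes an algebraically closed field containing $\C$.

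\subsection{Connections and their blocks}
Let $\Lambda=\Omega[[\NE(B)]]$, with monomials $Q^\beta$. A class $\xi\in H^2(B)$ defines the derivation $\xi Q\partial_Q:Q^\beta\mapsto(\xi\cdot\beta)Q^\beta$. Let $s=(s^a)$ be a finite list of even and odd variables.

\begin{definition}
A \emph{connection over $B$} is a free $\Z/2$-graded $\Lambda[[s,z]]$-module $M$ of finite rank, with supercommuting covariant derivatives
\[
\nabla_{s^a},\ \nabla_{z\partial_z},\ \nabla_{\xi Q\partial_Q}:M\to z^{-1}M ,
\]
and with a flat nondegenerate pairing which is sesquilinear for $z\mapsto-z$. We write $M_0$ for its fibre at $Q=s=z=0$.
\end{definition}

A connection can be pulled back along a parity preserving substitution $s=\varsigma(s')$ whose components lie in the maximal ideal of $\Lambda[[s']]$. We call $\varsigma$ a \emph{submersion} if its differential at $Q=s'=0$ is surjective. A submersion is a projection in suitable coordinates. So it has a section, and two submersions with the same target have a fibre product.

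Two connections are \emph{equivalent} if they become isomorphic after embedding their fields over $\C$ into a common field and pulling back along submersions. This relation is transitive, by amalgamation of fields and by the existence of fibre products.

The following splitting is standard; compare \cite{HYZZ24}.

\begin{lemma}\label{lem-split}
The decomposition of $M_0$ into joint generalized eigenspaces of the operators $z\nabla_{s^a}$, for $s^a$ even, lifts canonically to an orthogonal decomposition of the connection $M$.
\end{lemma}
\begin{proof}
Filter $M$ by giving $s^a$ and $z$ weight $1$, and $Q^\beta$ the degree of $\beta$ on an ample divisor. The commuting operators $D_a=z\nabla_{s^a}$ preserve this filtration, whose quotients have finite dimension. On a graded piece, $D_a$ is the sum of its action on $M_0$ and of the commuting nilpotent operator $z\partial_{s^a}$. Passing to the limit, we obtain a decomposition of $M$ into joint generalized eigenspaces which lifts that of $M_0$.

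Multiplication by each variable, and each operator $z\nabla$, is annihilated by $(\mathrm{ad}\,D_a)^2$. So these operators preserve the summands. The summands are free because $\Lambda[[s,z]]$ is local. They are orthogonal because $D_a$ is self-adjoint up to the topologically nilpotent operator $z\partial_{s^a}$ on $\Lambda[[s,z]]$.
\end{proof}

We call the summands the \emph{blocks} of $M$. A direct summand of $M$ whose fibre is a joint generalized eigenspace is the corresponding block. Hence the formation of blocks commutes with field extensions and with pullback along submersions.

\subsection{Atoms}
Let $f:W\to B$ be a morphism from a smooth connected projective variety, and let $\chi:H_2(W,\Z)\to\C^\times$ be a character. Choose a homogeneous basis $\{\phi_a\}$ of $H^*(W)$. Let $s=\sum s^a\phi_a$ be the general element of $H^*(W)$, and $t=\sum t^a\phi_a$ that of $\bigoplus_{k\neq1}H^{2k}(W)$. Put $\deg t^a=2-\deg\phi_a$ and $\deg y^\beta=2c_1(W)\cdot\beta$. Let $R_W$ be the ring of finite sums of homogeneous series
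\[
\sum_{\beta\in N(W)}y^\beta g_\beta(t),\qquad g_\beta\in\C[t].
\]
It is a domain. A \emph{generic point} for $W$ is an injective $\C$-algebra homomorphism $p:R_W\to\Omega$.

Define a product by
\begin{equation}\label{eq-product}
\int_W(a\star b)\cup c=\sum_{\beta\in\NE(W)}\sum_{k\geq0}\frac{\chi(\beta)\,y^\beta Q^{f_*\beta}}{k!}\langle a,b,c,t+s,\dots,t+s\rangle_{0,k+3,\beta}.
\end{equation}
By the dimension axiom, the coefficient of each monomial in $Q$ and $s$ lies in $R_W$. We apply $p$ to these coefficients. Let $E$ be the Euler field at $t+s$, and $\mu$ the grading operator. Then $H^*(W)\otimes\Lambda[[s,z]]$, with the Poincar\'e pairing and
\[
\nabla_{s^a}=\partial_{s^a}+z^{-1}\phi_a\star,\qquad
\nabla_{z\partial_z}=z\partial_z-z^{-1}E\star+\mu,\qquad
\nabla_{\xi Q\partial_Q}=\xi Q\partial_Q+z^{-1}f^*\xi\star,
\]
is a connection over $B$. We denote it by $\QDM(W/B,\chi,p)$, and omit $\chi$ when it is trivial. It is the Taylor expansion of the big quantum $D$-module at the generic point, with the Novikov variables of $B$ kept formal.

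We call $(H^*(W)\otimes\Omega,\star|_{Q=s=0})$ the \emph{vertical algebra}. Its primitive idempotents correspond to the blocks.

\begin{definition}
An \emph{atom over $B$} is the equivalence class of a block of some $\QDM(W/B,\chi,p)$. Let $A_B$ be the free abelian group on the atoms, and let $\fa_B(W,\chi)\in A_B$ be the sum of the blocks of $\QDM(W/B,\chi,p)$. For disconnected $W$ we sum over the components.
\end{definition}

Any two generic points become equal in a common extension field. So $\fa_B(W,\chi)$ does not depend on $p$. It depends only on the restriction of $\chi$ to the torsion subgroup. Indeed, if $\chi$ is trivial on the torsion, then $y^\beta\mapsto\chi(\beta)y^\beta$ is an automorphism of $R_W$.

\begin{definition}\label{def-Bfield}
A class $\alpha\in\Br(W)$ has an image in
$H^3(W,\Z)_{\mathrm{tors}}=\mathrm{Hom}(H_2(W,\Z)_{\mathrm{tors}},\C^\times)$.
A \emph{$B$-field} for $\alpha$ is a character $\chi$ of $H_2(W,\Z)$ extending this image. We then write $\alpha$ in place of $\chi$ in the above notation.
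\end{definition}

If $f$ is finite, the vertical algebra is the cohomology ring, so $\fa_B(W,\chi)$ is a single atom.

\subsection{Change of base and blow-ups}

\begin{lemma}\label{lem-push}
A morphism $g:B'\to B$ induces a homomorphism $g_*:A_{B'}\to A_B$ such that $g_*\fa_{B'}(W,\chi)=\fa_B(W,\chi)$ for every $f:W\to B'$.
\end{lemma}
\begin{proof}
Let $M$ be a connection over $B'$ with variables $s$, and let $u$ be a copy of the even variables. Let $\Gamma=\Omega[[N(B')]][[u]]$, with monomials $w^\beta$ for $\beta\in N(B')$. This is a local domain. The substitution
\begin{equation}\label{eq-subst}
Q^\beta\mapsto w^\beta Q^{g_*\beta},\qquad s\mapsto u+s
\end{equation}
turns $M$ into a connection $g_*M$ over $B$, whose field is an algebraic closure of the fraction field of $\Gamma$.

Let $s=\varsigma(s')$ be a submersion, and define $\Gamma'$ using the variables $s'$. Then (\ref{eq-subst}) takes $\varsigma$ to $\varsigma^\circ+\hat\varsigma$, where $\varsigma^\circ$ has components in the maximal ideal of $\Gamma'$ and $\hat\varsigma$ is a submersion. The even components of $\varsigma^\circ$ are part of a coordinate system over $\Omega[[N(B')]]$. So $u\mapsto\varsigma^\circ$ is an embedding $\Gamma\to\Gamma'$. Along this embedding, $g_*\varsigma^*M=\hat\varsigma^*g_*M$. Hence $g_*$ preserves equivalence.

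We have $g_*\QDM(W/B',\chi,p)=\QDM(W/B,\chi,p')$ by the divisor equation. Here $p'$ substitutes $y^\beta w^{f_*\beta}e^{u\cdot\beta}$ for $y^\beta$ and $t^a+u^a$ for $t^a$, and then applies $p$ to each coefficient. It is injective because $p$ is. Finally, distinct blocks of $M$ have disjoint joint spectra modulo the maximal ideal of $\Gamma$, and so also over its fraction field. We may thus define $g_*$ of a block $M$ to be the sum of the blocks of $g_*M$.
\end{proof}

Let $\varphi:\widetilde W\to W$ be the blow-up along a smooth connected centre $\iota:Z\to W$ of codimension $c\geq2$, with exceptional divisor $D$. Let $\tilde\tau$ be coordinates on $H^*(\widetilde W)$, and put
\[
S=\C[\fq^{\pm1/(2c-2)}][[\NE(W)]][[\tilde\tau]],\qquad\deg\fq=2c-2 .
\]
Send the Novikov monomials of $\tilde\beta\in\NE(\widetilde W)$ and $\gamma\in\NE(Z)$ to
\begin{equation}\label{eq-nov}
Q^{\varphi_*\tilde\beta}\fq^{-D\cdot\tilde\beta}\quad\text{and}\quad Q^{\iota_*\gamma}\fq^{-c_1(N_{Z/W})\cdot\gamma/(c-1)}.
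\end{equation}

\begin{theorem}[{Iritani \cite[Theorems 1.1 and 5.18]{Iri23}}]\label{thm-iritani}
There are a homogeneous change of variables
$(\tau,\varsigma_1,\dots,\varsigma_{c-1}):H^*(\widetilde W)\to H^*(W)\oplus H^*(Z)^{\oplus(c-1)}$,
with coefficients in $S$ and invertible Jacobian, and an isomorphism over $S[[z]]$
\[
\QDM(\widetilde W)\cong\tau^*\QDM(W)\oplus\bigoplus_{j=1}^{c-1}\varsigma_j^*\QDM(Z).
\]
It preserves the pairings and the connections in the directions of $\tilde\tau$, $z$ and $Q$.
\end{theorem}

\begin{proposition}\label{prop-blowup}
Let $W$ and $Z$ be smooth projective varieties over $B$.
\begin{enumerate}
\item[(i)] For a blow-up as above, $\fa_B(\widetilde W)=\fa_B(W)+(c-1)\fa_B(Z)$.
\item[(ii)] For a vector bundle $N$ of rank $r$ on $Z$, $\fa_B(\PP(N))=r\,\fa_B(Z)$.
\end{enumerate}
\end{proposition}
\begin{proof}
(i) By Lemma \ref{lem-push} we may assume $B=W$. Let $u$ be a copy of the even coordinates $\tilde\tau$, and let $\Omega$ contain the domain $\Gamma=\C[\fq^{\pm1/(2c-2)}][[N(W)]][[u]]$, with monomials $w^\beta$. In Theorem \ref{thm-iritani} substitute $Q^\beta\mapsto w^\beta Q^\beta$ and $\tilde\tau\mapsto u+s$.

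The left side becomes $\QDM(\widetilde W/W,\tilde p)$, where
\[
\tilde p(y^{\tilde\beta})=w^{\varphi_*\tilde\beta}\fq^{-D\cdot\tilde\beta}e^{u\cdot\tilde\beta},\qquad\tilde p(t^a)=u^a .
\]
In a homogeneous series, $\tilde\beta$ is determined by $\varphi_*\tilde\beta$ and the monomial in $t$. So $\tilde p:R_{\widetilde W}\to\Gamma$ is well defined. It is injective because $\varphi_*\tilde\beta$ and $D\cdot\tilde\beta$ determine $\tilde\beta$.

The map $\varsigma_j$ becomes $\varsigma_j^\circ(u)+\hat\varsigma_j$, where $\hat\varsigma_j$ vanishes at $Q=s=0$. By homogeneity, the $H^2$-component of $\varsigma_j^\circ(0)$ has complex coefficients. So we can define $p_j:R_Z\to\Gamma$ by
\[
p_j(y^\gamma)=w^{\iota_*\gamma}\fq^{-c_1(N_{Z/W})\cdot\gamma/(c-1)}e^{\varsigma_j^\circ\cdot\gamma},\qquad p_j(t^a)=(\varsigma_j^\circ)^a .
\]
The $j$-th summand becomes $\hat\varsigma_j^*\QDM(Z/W,p_j)$. Only finitely many $\gamma$ have a given image $\iota_*\gamma$. The even components of $\varsigma_j^\circ-\varsigma_j^\circ(0)$ are part of a coordinate system, and distinct exponentials are linearly independent over polynomials. Hence $p_j$ is injective. The same argument applies to $\tau$ and $W$.

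The map $(\hat\tau,\hat\varsigma_1,\dots,\hat\varsigma_{c-1})$ is invertible, so its components are submersions. The unit vector field of one factor acts by $1$ on the fibre of its own summand and by $0$ on the others. So the summands have disjoint joint spectra, and (i) follows.

(ii) We may assume $r\geq2$. Let $W=\PP(N\oplus\cO)\times\PP^1$, let $Y\cong Z\times\PP^1$ be the zero section, and identify $Z$ with $Z\times\{0\}\subset Y$. The blow-up of $W$ in the product of the ideals of $Y$ and $Z$ can be obtained in two ways. We may blow up $Z$, of codimension $r+1$, and then the strict transform of $Y$, which is isomorphic to $Y$. Or we may blow up $Y$, and then the preimage $\PP(N)$ of $Z$, which has codimension $2$. By (i),
\[
\fa_B(W)+r\,\fa_B(Z)+(r-1)\fa_B(Y)=\fa_B(W)+(r-1)\fa_B(Y)+\fa_B(\PP(N)).\qedhere
\]
\end{proof}

\section{Dominant atoms}\label{sec-dom}

\subsection{The vertical algebra}
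We say that a class on $W$ \emph{vanishes over} a subset $U\subset B$ if it restricts to zero on $f^{-1}(U)$. Let $B^\circ\subset B$ be the open set over which $f$ is smooth.

\begin{lemma}\label{lem-vertical}
The vertical algebra has the following properties.
\begin{enumerate}
\item[(i)] For $\gamma\in H^*(B)$, we have $f^*\gamma\star a=f^*\gamma\cup a$. This holds at $Q=0$ for all $s$.
\item[(ii)] Let $i:F\to W$ be a connected component of a fibre over $B^\circ$. Then $i^*$ is a homomorphism to the quantum cohomology of $F$ at the parameter $i^*t$, with Novikov monomials $y^{i_*\beta}$.
\item[(iii)] Let $U,U'\subset B$ be open in the classical topology. If $a$ vanishes over $U$ and $b$ over $U'$, then $a\star b$ vanishes over $U\cup U'$.
\end{enumerate}
\end{lemma}
\begin{proof}
The coefficients of $a\star b$ are classes of the form
\[
(\mathrm{ev}_3)_*\big(\mathrm{ev}_1^*a\cup\mathrm{ev}_2^*b\cup\theta\cap[\mathcal M]^{\mathrm{vir}}\big),
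\]
where $\mathcal M$ is a space of stable maps of a class $\beta$ with $f_*\beta=0$. All the maps $f\circ\mathrm{ev}_j:\mathcal M\to B$ coincide.

For (i), move $f^*\gamma$ to the second marking and use that $1$ is the unit. For (ii), the Gysin restriction of $[\mathcal M]^{\mathrm{vir}}$ to a point of $B^\circ$ is the virtual class for the fibre \cite[\S7]{BF97}, since the normal bundle of the fibre is trivial and the genus is $0$. For (iii), the class $\mathrm{ev}_1^*a\cup\mathrm{ev}_2^*b$ vanishes over $U\cup U'$, and proper pushforward in Borel--Moore homology commutes with restriction to open sets.
\end{proof}

Fix an ample class $\xi$ on $B$. A block $M$ is \emph{dominant} if $(z\nabla_{\xi Q\partial_Q})^d\neq0$ on $M_0$. This is a property of its atom. Let $\dom:A_B\to A_B$ be the projection onto the span of the dominant atoms.

By Lemma \ref{lem-vertical}(i), the block of a primitive idempotent $e$ is dominant if and only if $f^*\xi^d\cup e\neq0$. So $W$ has no dominant blocks unless $f$ is surjective. If $f$ is surjective, the connected components $F$ of a general fibre are homologous, and the condition is $[F]\cup e\neq0$. In particular it implies $i^*e\neq0$.

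\begin{lemma}\label{lem-nondom}
Let $f$ be surjective, and let $e$ be the idempotent of a block which is not dominant.
\begin{enumerate}
\item[(i)] The class $e$ vanishes over every point of $B^\circ$.
\item[(ii)] If $e$ vanishes over every point of a compact set $C\subset B$, then all classes $e\star a$ vanish over $C$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $i$ be the inclusion of a whole fibre over $B^\circ$. Since $i_*i^*e=0$, the class $i^*e$ is orthogonal to the image of $i^*$. By \cite[4.1.1, 4.2.6]{Del71}, this image is the invariant part of a semisimple monodromy representation. So the Poincar\'e pairing is nondegenerate on it, and $i^*e=0$.

(ii) As $f$ is proper, $C$ is covered by finitely many open sets over which $e$ vanishes. Apply Lemma \ref{lem-vertical}(iii) to $e\star a=e\star\cdots\star e\star a$.
\end{proof}

\subsection{An invariant of varieties over the function field}
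For a field $E$ of characteristic $0$, put $\cK(E)=K_0(\Var_E)/(\LL-1)$, where $\LL=[\mathbb A^1]$. Let $K=\C(B)$. A \emph{model} of a smooth projective $K$-variety $V$ is a smooth complex projective variety $W\to B$ with generic fibre $V$, all of whose components dominate $B$.

\begin{proposition}\label{prop-measure}
There is a unique homomorphism of groups $\At_B:\cK(K)\to A_B$ such that $\At_B([V])=\dom\fa_B(W)$ whenever $W$ is a model of $V$.
\end{proposition}
\begin{proof}
Two models of $V$ are isomorphic over a dense open subset of $B$. By weak factorization \cite[Theorem 0.3.1]{AKMW02}, they are connected by blow-ups and blow-downs whose centres do not dominate $B$. The intermediate varieties are projective and map to one of the two models, hence to $B$. So $\dom\fa_B(W)$ depends only on $V$, by Proposition \ref{prop-blowup}(i).

By \cite[Theorem 3.1]{Bit04}, $K_0(\Var_K)$ is generated by the smooth projective varieties, subject to $[\emptyset]=0$ and the relations $[\mathrm{Bl}_ZV]-[\PP(N_{Z/V})]=[V]-[Z]$. Choose a model of $V$ in which the closure of $Z$ is smooth. Then Proposition \ref{prop-blowup} gives these relations, and also $\At_B([V\times\PP^1])=2\At_B([V])$.
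\end{proof}

We extend $\At_B$ linearly to $\cK(K)_\Q$. Note that $\At_B(1)=\fa_B(B)$ is a single atom. We do not claim any multiplicativity for $\At_B$.

\begin{lemma}\label{lem-finite}
Let $g:B'\to B$ be surjective and generically finite. For $v\in\cK(\C(B'))$, regarded also as a class over $K$, we have $\At_B(v)=\dom g_*\At_{B'}(v)$.
\end{lemma}
\begin{proof}
Let $M=\QDM(W/B',p)$. By Lemma \ref{lem-push}, we must show that a block $M'$ of $M$ which is not dominant gives no dominant block over $B$.

Let $J$ be the closed ideal spanned by the $Q^\beta$ with $g_*\beta\neq0$. By the argument of Lemma \ref{lem-vertical}(i), the operator $T=(z\nabla_{(g^*\xi)Q\partial_Q})^d$ acts on $M/JM$ as the cup product with a positive multiple of the class of a fibre. This is a constant matrix, so its cokernel is free. Hence the cokernel of $T$ on the summand $M'/JM'$ is free too. Since $T$ is zero on $M'_0$, it is zero on $M'/JM'$, and therefore on $(g_*M')_0$.
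\end{proof}

We shall need to distinguish atoms by their rank on a fibre. Blowing up the base makes this rank visible. Let $\rk:A_B\to\Z$ be the rank homomorphism.

\begin{lemma}\label{lem-rank}
Suppose $d\geq2$. Let $W$ be a model of $V$, and let $b(V)$ be the total Betti number of a whole general fibre. If $B_m$ is the blow-up of $B$ at $m$ points of $B^\circ$, then
\[
0\leq\rk\At_{B_m}([V])-m(d-1)b(V)\leq b(W).
\]
\end{lemma}
\begin{proof}
The model $W_m=W\times_BB_m$ is the blow-up of $W$ along $m$ fibres. So $b(W_m)=b(W)+m(d-1)b(V)$. By Lemma \ref{lem-nondom}, the blocks which are not dominant restrict to zero on the exceptional divisors. The kernel of this restriction is contained in $H^*(W)\otimes\Omega$. So these blocks have total rank at most $b(W)$.
\end{proof}

\section{Monodromy and congruences}\label{sec-cong}

\subsection{A generic point with many automorphisms}\label{sec-hahn}
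Let $W$ be smooth, connected and projective. Choose a total order on the group $H_2(W,\Q)$ which refines the degree on an ample class. Let $l$ be the number of variables $t^a$. Order $\Q^l\oplus H_2(W,\Q)$ lexicographically, comparing the components in $\Q^l$ first. Let $\Omega$ be the field of complex Hahn series with this group of exponents, and write its monomials as $t^\kappa y^\gamma$.

The field $\Omega$ is algebraically closed. Elements of $R_W$ have well-ordered support, so the inclusion $p:R_W\to\Omega$ is a generic point. The series involving only $\kappa\geq0$ form a valuation ring $\mathcal V$ containing $R_W$. Reduction modulo its maximal ideal sets $t=0$, and we denote it by a bar.

A class $D\in H^2(W,\Q)$ defines an automorphism of $\Omega$ over $\C$,
\begin{equation}\label{eq-sigma}
\sigma_D(t^\kappa y^\gamma)=e^{2\pi i\,D\cdot\gamma}\,t^\kappa y^\gamma .
\end{equation}
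It preserves $\mathcal V$. If $D$ is integral, it fixes $R_W$.

\subsection{The congruence}
Let $Q^n$ be a smooth complex quadric of dimension $n\geq3$, with hyperplane class $h$ and line class $\ell$. In its small quantum cohomology, $h$ has the $n$ simple eigenvalues
\begin{equation}\label{eq-eigen}
\zeta^j(4y^\ell)^{1/n},\qquad\zeta=e^{2\pi i/n},\quad j\in\Z/n ,
\end{equation}
and its only other eigenvalue is $0$. The multiplicity $\epsilon_n$ of $0$ is $1$ for odd $n$ and $2$ for even $n$. See \cite{Bea95}, or \cite[\S3]{Hu22}, where these numbers, multiplied by $n$, are the critical values of the mirror.

\begin{proposition}\label{prop-cong}
Let $V$ be a smooth connected projective $K$-variety with a line bundle $\mathcal L$. Suppose that a geometric connected component of $V$ is a product $F_0\times(Q^n)^k$ with $n\geq3$, on which $\mathcal L$ is $\cO\boxtimes\cO(1)^{\boxtimes k}$. Suppose that $k=1$, or that $n$ is a prime greater than $k$. Then $\At_B([V])$ is congruent modulo $nA_B$ to a sum of at most $b(F_0)\epsilon_n^k$ atoms.
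\end{proposition}
\begin{proof}
Let $W$ be a model, and let $D\in H^2(W,\Z)$ be the first Chern class of an extension of $\mathcal L$. A connected component $i:F\to W$ of a general fibre is a product of the same form, and $i^*D=h_1+\dots+h_k$. Let $\ell_1,\dots,\ell_k\in H_2(W,\Q)$ be the classes of lines in the quadric factors. Then $D\cdot\ell_a=1$.

We use the generic point of Section \ref{sec-hahn}. Since $\sigma_D$ fixes $R_W$, it permutes the primitive idempotents of the vertical algebra. The block of $\sigma_D(e)$ is obtained from that of $e$ by applying $\sigma_D$ to the coefficients. So the two blocks define the same atom.

Let $e$ be dominant, and let $\lambda_e$ be the unique eigenvalue of $D\star$ on the local algebra of $e$. By Lemma \ref{lem-vertical}(ii), the nonzero idempotent $i^*e$ is a generalized eigenvector of $i^*D\star$ on $H^*(F)\otimes\Omega$, with eigenvalue $\lambda_e$. The matrix of this operator has entries in $\mathcal V$, and reduces to small quantum multiplication. So $\lambda_e\in\mathcal V$. By (\ref{eq-eigen}) and the product formula \cite{Beh99}, the eigenvalues of the reduction are the sums
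\begin{equation}\label{eq-sums}
4^{1/n}\sum_{a\in I}\zeta^{j_a}y^{\ell_a/n},\qquad I\subset\{1,\dots,k\},\quad j_a\in\Z/n .
\end{equation}

The automorphism $\sigma_D$ multiplies each of these sums by $\zeta$. Hence, if $\bar\lambda_e\neq0$, the length of the orbit of $e$ is divisible by $n$. These idempotents contribute $0$ modulo $n$.

If $n$ is prime, a nonempty sum of fewer than $n$ of the $n$-th roots of unity is not zero. So under either hypothesis, (\ref{eq-sums}) vanishes only for $I=\emptyset$. Therefore the eigenvalues of $i^*D\star$ which reduce to $0$ have total multiplicity $b(F_0)\epsilon_n^k$. The classes $i^*e$ are nonzero orthogonal idempotents, and so are linearly independent. Thus at most $b(F_0)\epsilon_n^k$ dominant idempotents have $\bar\lambda_e=0$.
\end{proof}

We will apply the proposition through the following observation. Suppose that a fixed element of $A_B$ is congruent modulo $n$ to a sum of at most $c$ atoms, for arbitrarily large $n$. Then it is itself a sum of at most $c$ atoms.

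\section{Quadrics and Clifford algebras over the function field}\label{sec-cliff}

All quadratic forms are nondegenerate, and $\HH$ is the hyperbolic plane. For a form $q$ of rank $m$ over a field $E\supset\C$, let $V(q)\subset\PP^{m-1}_E$ be its quadric, and put
\[
x(q)=[V(q)]-(m-2)\in\cK(E).
\]
The quadric $V(q\perp\HH)$ is the disjoint union of an affine space, a point, and a line bundle over $V(q)$. Hence
\begin{equation}\label{eq-hyp}
x(q\perp\HH)=x(q).
\end{equation}

Let $A$ be an Azumaya algebra of degree $r$ over an \'etale $E$-algebra $L$, with Severi--Brauer variety $P$. We put
\[
\langle A\rangle=\tfrac2r[P]-[\Spec L]\in\cK(E)_\Q .
\]
The Severi--Brauer variety of $M_k(A)$ is the disjoint union of $k$ vector bundles over $P$. So $\langle A\rangle$ depends only on the Morita class of $A$ over $E$. The goal of this section is the identity
\begin{equation}\label{eq-goal}
\At_B(x(q))=\At_B(\langle C_0(q)\rangle)
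\end{equation}
for all forms $q$ of rank at least $3$ over $K$.

\subsection{Effectivity}

\begin{lemma}\label{lem-eff}
Let $q$ be a form over $K$.
\begin{enumerate}
\item[(i)] Suppose $q$ has odd rank. Let $V$ be a smooth connected projective $K$-variety with geometric connected component $F_0$. Then $\At_B([V]\,x(q)^k)$ is a sum of at most $b(F_0)$ atoms, for every $k\geq0$.
\item[(ii)] If $q$ has even rank, $\At_B(x(q))$ is a sum of at most two atoms.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $T=V(q\perp\HH^j)$, of dimension $n$. By (\ref{eq-hyp}),
\[
[V\times T^k]=[V]\,(n+x(q))^k\equiv[V]\,x(q)^k\pmod n .
\]
In case (i), $n$ can be any large prime. In case (ii), take $V=\Spec K$, $k=1$, and $n$ large and even. Both assertions follow from Proposition \ref{prop-cong}.
\end{proof}

\subsection{Forms of odd rank}

\begin{lemma}\label{lem-spread}
Let $S$ be a $K$-variety and $\rho\in K_0(\Var/S)_\Q$. Suppose that the fibre of $\rho$ at every scheme-theoretic point $\eta\in S$ vanishes in $\cK(K(\eta))_\Q$. Then the image of $\rho$ in $\cK(K)_\Q$ is zero.
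\end{lemma}
\begin{proof}
The vanishing at a generic point of $S$ involves finitely many varieties and scissor relations. These spread out over a nonempty open subset of $S$. We conclude by Noetherian induction.
\end{proof}

Let $q$ be a form of odd rank $m\geq3$ over $K$. Call an extension $E/K$ \emph{reducing} for $q$ if $q_E\cong q'\perp\HH^{(m-3)/2}$ for a form $q'$ of rank $3$.

\begin{proposition}\label{prop-descent}
If $v\in\cK(K)_\Q$ vanishes in $\cK(E)_\Q$ for every extension $E$ which is reducing for $q$, then $\At_B(v)=0$.
\end{proposition}
\begin{proof}
Write $x=x(q)$. Let $S_j$ be the variety of flags of isotropic subspaces of dimensions $1,\dots,j$. The fibres of $S_j\to S_{j-1}$ are quadrics of dimension $m-2j$, whose forms are Witt equivalent to $q$. By (\ref{eq-hyp}) and Lemma \ref{lem-spread}, $[S_j]=(x+m-2j)[S_{j-1}]$.

All residue fields of $S_{(m-3)/2}$ are reducing for $q$. So Lemma \ref{lem-spread} gives
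\[
(x+3)(x+5)\cdots(x+m-2)\,v=0,
\]
where the product is empty if $m=3$. Fix an atom, and let $c_k$ be its coefficient in $\At_B(vx^k)$. The sequence $(c_k)_{k\geq0}$ satisfies the corresponding linear recurrence. It is thus a linear combination of the sequences $(-3)^k,(-5)^k,\dots,(2-m)^k$.

But $v$ is a linear combination of classes of smooth connected projective varieties. So $(c_k)$ is bounded, by Lemma \ref{lem-eff}(i). Hence it is zero, and in particular $c_0=0$.
\end{proof}

\begin{corollary}\label{cor-odd}
The identity (\ref{eq-goal}) holds if $q$ has odd rank.
\end{corollary}
\begin{proof}
Over a reducing extension, $C_0(q)$ is Morita equivalent to the quaternion algebra $C_0(q')$, whose Severi--Brauer variety is the conic $V(q')$. So both $x(q)$ and $\langle C_0(q)\rangle$ become $[V(q')]-1$. Apply Proposition \ref{prop-descent} to their difference.
\end{proof}

\subsection{Forms of even rank}
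Let $q=q_1\perp\langle a\rangle$ have even rank at least $4$. Let $L$ be the centre of $C_0(q)$, a quadratic \'etale $K$-algebra. Then $C_0(q)\cong C_0(q_1)\otimes_KL$ \cite[Chapter V, \S2]{Lam05}. Put $\delta=[\Spec L]$ and $x_1=x(q_1)$, so that $\langle C_0(q)\rangle=\delta\,\langle C_0(q_1)\rangle$. As in Corollary \ref{cor-odd}, Proposition \ref{prop-descent} gives
\begin{equation}\label{eq-delta}
\At_B(\langle C_0(q)\rangle)=\At_B(\delta x_1).
\end{equation}

For a quasiprojective $K$-variety $T$, let $\Res T$ be the Weil restriction of $T_L$ to $K$. It is the quotient of $T\times T\times\Spec L$ by the involution which exchanges the two factors $T$ and conjugates $L$.

\begin{lemma}\label{lem-nu}
Let $T=V(q_1\perp\HH^j)$, of odd dimension $n$. The class
\[
\nu=[\Res T]-n-\tbinom n2\delta-n\,\delta x_1
\]
does not depend on $j$, and $\At_B(\nu)$ is zero or a single atom. Over every extension which is reducing for $q_1$, we have $x(q)=\delta x_1+\nu-1$.
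\end{lemma}
\begin{proof}
If a variety is the disjoint union of subvarieties $T_k$, its $\Res$ is the disjoint union of the $\Res T_k$ and of the $(T_k\times T_l)_L$ with $k<l$. Also, $\Res$ takes affine spaces to affine spaces and vector bundles to vector bundles. So for $T'=V(q_1\perp\HH^{j+1})$, the decomposition used in (\ref{eq-hyp}) gives
\[
[\Res T']=2+[\Res T]+\delta\,(1+2[T])=[\Res T]+2+(2n+1)\delta+2\delta x_1 .
\]
Thus $\nu$ does not depend on $j$. This computation is valid over any extension of $K$.

Since $n$ is odd, $\nu\equiv[\Res T]$ modulo $n$. Geometrically $\Res T$ is $Q^n\times Q^n$, and $\cO(1)\boxtimes\cO(1)$ descends to it. Proposition \ref{prop-cong}, with $k=2$ and $n$ a large prime, gives the second assertion.

Over a reducing extension, $q_1$ is Witt equivalent to a form $q'$ of rank $3$, with conic $C$. Computing $\nu$ from $q'$, we find
\begin{equation}\label{eq-nu}
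\nu=[\Res C]-1-\delta x_1 .
\end{equation}
The quadric surface $V(q'\perp\langle a\rangle)$ is isomorphic to $\Res C$ \cite[Th\'eor\`eme 2.5]{CTS93}. So $[\Res C]=2+x(q)$, which proves the last assertion.
\end{proof}

\begin{proposition}\label{prop-evenrank}
The identity (\ref{eq-goal}) holds if $q$ has even rank.
\end{proposition}
\begin{proof}
By Lemma \ref{lem-nu} and Proposition \ref{prop-descent},
\begin{equation}\label{eq-four}
\At_B(x(q))+\At_B(1)=\At_B(\delta x_1)+\At_B(\nu).
\end{equation}
In view of (\ref{eq-delta}), it remains to show that $\At_B(\nu)=\At_B(1)$.

Suppose first that $L=K\times K$. Over a reducing extension, $[\Res C]=[C]^2=2[C]$ and $\delta x_1=2[C]-2$. So $\nu=1$ there, by (\ref{eq-nu}), and Proposition \ref{prop-descent} applies. Suppose next that $d\leq1$. By Tsen's theorem $K$ itself is reducing and $C=\PP^1$. Then $[\Res C]=2+\delta$ and $x_1=1$, so $\nu=1$.

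Now let $L$ be a field and $d\geq2$. Let $B_m$ be the blow-up of $B$ at $m$ general points. It has the same function field, so (\ref{eq-four}) also holds over $B_m$. By Lemmas \ref{lem-eff} and \ref{lem-nu}, the element $\At_{B_m}(x(q))$ is effective, and each term on the right of (\ref{eq-four}) is zero or a single atom. For $\delta x_1$ we use that $\Spec L$ is connected. So the atom $\At_{B_m}(1)$ equals $\At_{B_m}(\delta x_1)$ or $\At_{B_m}(\nu)$.

Let $n_1=\dim V(q_1)$. Then $\delta x_1=[V(q_1)_L]-n_1[\Spec L]$, and $b(V(q_1)_L)=2(n_1+1)$. As $m\to\infty$, Lemma \ref{lem-rank} gives
\[
\rk\At_{B_m}(\delta x_1)=2m(d-1)+O(1),\qquad\rk\At_{B_m}(1)=m(d-1)+O(1).
\]
Hence $\At_{B_m}(\nu)=\At_{B_m}(1)$ for large $m$. By Lemma \ref{lem-finite} the same equality holds over $B$.
\end{proof}

\begin{remark}\label{rem-false}
The classes $x(q)$ and $\langle C_0(q)\rangle$ are in general different in $\cK(K)_\Q$. Let $q$ be the Pfister form $\langle\langle t_1,t_2,t_3\rangle\rangle$ over $K=\C(t_1,t_2,t_3)$. Then $C_0(q)$ is split, so their equality would mean $[V(q)]=8$. The motivic Serre invariant \cite{Nic11} is a ring homomorphism $\cK(E((t)))\to\cK(E)$. It sends $[V(q'\perp tq'')]$ to $[V(q')]+[V(q'')]$ for forms $q',q''$ over $E$. Applied three times, it sends $[V(q)]$ to $0$. This remark is not used in the proofs.
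\end{remark}

\section{The decomposition theorems}\label{sec-main}

\subsection{Severi--Brauer schemes and \texorpdfstring{$B$}{B}-fields}

\begin{proposition}\label{prop-SB}
Let $Y$ be smooth, connected and projective. Let $\alpha\in\Br(Y)$ be represented at the generic point by $A=C_0(q)$, where $q$ has odd rank at least $3$ over $\C(Y)$. Then $\At_Y(\langle A\rangle)=\fa_Y(Y,\alpha)$.
\end{proposition}
\begin{proof}
Let $f:P\to Y$ be a Severi--Brauer scheme of class $\alpha$ and relative dimension $r-1$, with $r$ even. By the definition of $\langle A\rangle$,
\begin{equation}\label{eq-P}
\dom\fa_Y(P)=\tfrac r2\big(\fa_Y(Y)+\At_Y(\langle A\rangle)\big).
\end{equation}
The element $\At_Y(\langle A\rangle)$ is effective, by Corollary \ref{cor-odd} and Lemma \ref{lem-eff}. So one of the blocks of $P$ has the atom $\fa_Y(Y)$.

Put $h=c_1(T_{P/Y})/r$, and let $\ell$ be the class of a line in a fibre, so that $h\cdot\ell=1$. The map $H_2(P,\Z)\to H_2(Y,\Z)$ is surjective, with kernel generated by $\ell$. Therefore
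\[
\chi(f_*\beta)=e^{2\pi i\,h\cdot\beta}
\]
defines a character of $H_2(Y,\Z)$. Over a closed oriented surface mapping to $Y$, the bundle $P$ is the projectivization of a vector bundle $N$, and the value of $\chi$ is $e^{2\pi i\deg N/r}$. So, up to inversion, $\chi$ is given by the class of $P$ in $H^2(Y,\mu_r)$. Since $2\alpha=0$, it is a $B$-field for $\alpha$, and $\chi^2$ is trivial on the torsion.

Use the generic point of Section \ref{sec-hahn} for $P$. By the Leray--Hirsch theorem and Lemma \ref{lem-vertical}, restriction from the vertical algebra to a fibre $\PP^{r-1}$ is surjective with nilpotent kernel. On the fibre, the eigenvalues of $h\star$ have the distinct reductions $e^{2\pi ij/r}y^{\ell/r}$. So there are exactly $r$ blocks $M_j$, indexed by $j\in\Z/r$.

Let $\theta$ be the automorphism $Q^\beta\mapsto\chi(\beta)Q^\beta$ of $\Lambda$. It acts on connections over $Y$, preserves equivalence, and takes $\fa_Y(Y,\chi^j)$ to $\fa_Y(Y,\chi^{j+1})$. By (\ref{eq-sigma}), $\sigma_h$ and $\theta$ act in the same way on each monomial $y^\beta Q^{f_*\beta}$ of (\ref{eq-product}). Hence $\sigma_h\QDM(P/Y,p)=\theta\QDM(P/Y,p)$. Now $\sigma_h$ multiplies $y^{\ell/r}$ by $e^{2\pi i/r}$, while $\theta$ acts trivially at $Q=0$. So $\sigma_hM_j=\theta M_{j+1}$, and $M_j$ is equivalent to $\theta M_{j+1}$. It follows that
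\[
\fa_Y(P)=\sum_{j\in\Z/r}\fa_Y(Y,\chi^j)=\tfrac r2\big(\fa_Y(Y)+\fa_Y(Y,\alpha)\big).
\]
These atoms are dominant. Comparing with (\ref{eq-P}) completes the proof.
\end{proof}

\subsection{Arbitrary degenerations}

\begin{theorem}\label{thm-general}
Let $X\to B$ be a morphism of smooth connected projective varieties with generic fibre $V(q)$, where $q$ has rank $n+2\geq3$. Then
\[
\dom\fa_B(X)=n\,\fa_B(B)+\At_B(\langle C_0(q)\rangle).
\]
The last term is a sum of at most two atoms, and depends only on the Morita class of $C_0(q)$ over $\C(B)$. If the class of $C_0(q)$ extends to $\alpha\in\Br(Y)$ for a model $Y\to B$ of its centre, the last term equals $\dom\fa_B(Y,\alpha)$.
\end{theorem}
\begin{proof}
The left side is $\At_B(n+x(q))$. So the formula follows from Corollary \ref{cor-odd} and Proposition \ref{prop-evenrank}, and the bound from Lemma \ref{lem-eff}. Morita invariance holds already for $\langle C_0(q)\rangle$.

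Over the function field of each component of $Y$, the algebra $C_0(q)$ is the even Clifford algebra of a form of odd rank. This form is $q$ if $n$ is odd, and $q_1$ if $n$ is even. The last assertion therefore follows from Proposition \ref{prop-SB} and Lemmas \ref{lem-finite} and \ref{lem-push}.
\end{proof}

\subsection{Simple degeneration}
Now let $\pi:X\to B$ be a quadric fibration with simple degeneration, as in the introduction. \'Etale locally on $B$, its equation is the sum of a nondegenerate form and a form $\langle g\rangle$ of rank one. Since $X$ is smooth, $\Delta=\{g=0\}$ is smooth.

If $n$ is even, the double cover $\widetilde B$ is thus smooth, and the sheaf of even Clifford algebras is an Azumaya algebra on it \cite[Proposition 3.13]{Kuz08}. We denote its class by $\alpha$. If $n$ is odd, the two rulings of the singular fibres form an \'etale double cover of $\Delta$. We call $\pi$ \emph{standard} if this cover is nontrivial on every component of $\Delta$.

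\begin{lemma}\label{lem-alldom}
If $n$ is even, or if $n$ is odd and $\pi$ is standard, then every block of $X$ over $B$ is dominant.
\end{lemma}
\begin{proof}
Let $e$ be the idempotent of a block which is not dominant. By Lemma \ref{lem-nondom}(i) it vanishes on the smooth fibres. So its restriction to a singular fibre lies in the kernel of the specialization map to a nearby smooth fibre.

A singular fibre is a cone over $Q^{n-1}$. If $n$ is even, its cohomology is spanned by the powers of the hyperplane class, and the kernel is zero. If $n$ is odd, the kernel has dimension one, and exchanging the rulings acts on it by $-1$. These kernels form a local system on $\Delta$, of which $e$ defines a flat section. This section is zero because $\pi$ is standard.

So $e$ vanishes on every fibre. Lemma \ref{lem-nondom}(ii), with $C=B$, gives $e=0$, a contradiction.
\end{proof}

\begin{theorem}\label{thm-odd}
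Let $\pi:X\to B$ be standard, of odd relative dimension $n$. Then
\[
\fa_B(X)=n\,\fa_B(B)+\At_B(\langle C_0(q)\rangle).
\]
The last term depends only on the class of $C_0(q)$ in $\Br(\C(B))$. If $\Delta=\emptyset$, it equals $\fa_B(B,\alpha)$, where $\alpha\in\Br(B)$ is the class of the even Clifford algebra.
\end{theorem}
\begin{proof}
Combine Theorem \ref{thm-general} and Lemma \ref{lem-alldom}.
\end{proof}

In the next statement, if $\widetilde B$ is disconnected, its quantum $D$-module means the direct sum over its two components, each with its own generic point.

\begin{theorem}\label{thm-even}
Let $\pi:X\to B$ have even relative dimension $n\geq2$ and simple degeneration, and let $p:R_X\to\Omega$ be a generic point. After enlarging $\Omega$, there are generic points $p_0$ for $\widetilde B$ and $p_1,\dots,p_n$ for $B$, an invertible formal change of variables
\[
\varsigma=(\varsigma_0,\dots,\varsigma_n):H^*(X)\to H^*(\widetilde B)\oplus H^*(B)^{\oplus n}
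\]
over $\Lambda=\Omega[[\NE(B)]]$, and an isomorphism of connections with pairings
\begin{equation}\label{eq-main}
\QDM(X/B,p)\cong\varsigma_0^*\QDM(\widetilde B/B,\alpha,p_0)\oplus\bigoplus_{j=1}^n\varsigma_j^*\QDM(B/B,p_j).
\end{equation}
The differential of $\varsigma$ is an isomorphism of big quantum cohomology algebras.
\end{theorem}
\begin{proof}
Since $\widetilde B\to B$ is finite and surjective, each component of $\widetilde B$ has a single block, which is dominant. So Theorem \ref{thm-general} and Lemma \ref{lem-alldom} give
\begin{equation}\label{eq-atoms}
\fa_B(X)=\fa_B(\widetilde B,\alpha)+n\,\fa_B(B).
\end{equation}
This matches each block $M$ of $\QDM(X/B,p)$ with the connection $M'$ of $B$ or of a component of $\widetilde B$. After finitely many enlargements of $\Omega$, each such pair becomes isomorphic on pullback along submersions. Composing with a section of the submersion for $M$, we see that $M$ is a pullback of $M'$. This gives $\varsigma$ and (\ref{eq-main}).

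For a vector field $v$ on $H^*(X)$, the operator $z\nabla_v$ acts at $z=0$ as $v\star$ on the left of (\ref{eq-main}), and as $d\varsigma(v)\star$ on the right. If $d\varsigma(v)=0$ at $Q=s=0$, then $v=v\star1=0$ there. So $d\varsigma$ is injective at this point. The two sides of (\ref{eq-main}) have the same rank, so $\varsigma$ is invertible. Each quantum cohomology algebra is identified with its algebra of multiplication operators, so $d\varsigma$ is an algebra isomorphism.
\end{proof}

As usual, we call the big quantum cohomology of $W$ generically semisimple if the algebra (\ref{eq-product}), with $B$ a point and $s=0$, is semisimple at a generic point.

\begin{corollary}\label{cor-ss}
\begin{enumerate}
\item[(i)] In Theorem \ref{thm-even}, the big quantum cohomology of $X$ is generically semisimple if and only if this holds for $B$ and for $(\widetilde B,\alpha)$.
\item[(ii)] In Theorem \ref{thm-general}, if the big quantum cohomology of $X$ is generically semisimple, then so is that of $B$.
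\end{enumerate}
\end{corollary}
\begin{proof}
Generic semisimplicity means that all atoms over a point have rank one. Let $g$ be the map from $B$ to a point. The homomorphism $g_*$ of Lemma \ref{lem-push} preserves effective elements. Apply it to (\ref{eq-atoms}) for (i), and to the effective element $\fa_B(X)-n\,\fa_B(B)$ for (ii).
\end{proof}

\end{document}
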